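# Highly connected digraphs have highly connected orientations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jackson and Thomassen conjectured in 1989 that every $2k$-strong digraph has a spanning $k$-strong subdigraph without directed 2-cycles. It has remained open, even for $k=2$, whether any function of $k$ suffices in place of $2k$. We prove that $256k^2$ suffices. We start from the rigid-subgraph packing method of Garamvölgyi, Jordán, Király and Villányi. In a digraph it yields two rigid structures that may use a 2-cycle in opposite directions. We resolve all such conflicts at once by rounding a determinant.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs. A *digon* is a pair of opposite arcs, and an arc in no digon is *single*. An *orientation* of a digraph is obtained by deleting exactly one arc from each digon. A digraph is *$k$-strong* if it has more than $k$ vertices and remains strongly connected after the deletion of any set of fewer than $k$ vertices.

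Jackson and Thomassen [13] conjectured that every $2k$-strong digraph has a $k$-strong orientation. The qualitative form of their conjecture is stated explicitly in [17].

**Conjecture.** For every $k$ there is an integer $f(k)$ such that every $f(k)$-strong digraph has a $k$-strong orientation.

### Previous results

Boesch and Tindell [4] proved that one can take $f(1)=2$. Jackson [8] proved that every $2k$-arc-strong digraph has a $k$-arc-strong orientation. For vertex-connectivity and $k\ge2$, only special classes have been settled.

* **Symmetric digraphs**, that is, undirected graphs. Jordán [9] settled $k=2$, and Thomassen [14] obtained the sharp value $4$. Garamvölgyi, Jordán, Király and Villányi [6] settled all $k$ with the bound $320k^2$. Bai, Bang-Jensen and Yan [1] improved this to $(8+o(1))k^2$.
* **Generalizations of tournaments.** The bound $3k-2$ holds for locally semicomplete digraphs (Guo [7]) and for quasi-transitive digraphs [2]. Zhou, Bang-Jensen, Zhou and Yan [17] proved the bounds $4k+1$ for extended semicomplete digraphs and $5k$ for semicomplete split digraphs.
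* **Dense digraphs.** Bang-Jensen and Wei [3] proved that minimum semidegree $\lfloor (n+k-1)/2\rfloor$ suffices when the number $n$ of vertices is large.

The 2026 papers [3, 17] both record that the existence of $f(2)$ is open for general digraphs.

### The new result

We prove the qualitative conjecture for all $k$ and all digraphs.

**Theorem 1.** For $k\ge2$, every $32(k-1)(8k-7)$-strong digraph has a $k$-strong orientation.

Thus one can take $f(k)=256k^2$, and every $288$-strong digraph has a $2$-strong orientation. Equivalently, in every sufficiently connected mixed graph, the undirected edges can be oriented so that the result is $k$-strong.

The quadratic order matches the best known for undirected graphs, although the constant in [1] is smaller in that case. We do not prove the exact bound $2k$.

### The method

The key idea of [6] is to find two edge-disjoint rigid spanning subgraphs. One is oriented with prescribed in-degrees and the other with prescribed out-degrees. In a digraph the single arcs cannot be reoriented, so this last step is unavailable.

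We find the two degree-constrained structures separately and allow them to conflict (Section 3). We then use a matrix whose rank and kernels certify that an orientation is $k$-strong (Section 4). The matrix is built so that reversing the choice on one digon is a rank-one change that preserves the prescribed kernel vectors. Its minors are therefore affine in each choice, which lets us round all choices without losing rank (Section 5).

We use Whiteley's cofactor version of rigidity [16]. Section 2 adapts arguments from [6, 15, 16], with proofs included. Linear-algebraic certificates of connectivity go back to Linial, Lovász and Wigderson [10] and, for digraphs, to Cheriyan and Reif [5]. For the relation between rank-one matrices and matroid intersection, see Lovász [11].

The proof of Theorem 1 relies on two classical results; see [12, Chapter 11].

**Rado–Perfect theorem.** Let $(S_i)_{i\in I}$ be a finite family of subsets of a matroid with rank function $\rho$. Call $J\subseteq I$ independent if there are distinct representatives $s_i\in S_i$, $i\in J$, forming an independent set. This defines a matroid on $I$, in which the rank of $Z$ is
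$$\min_{Z'\subseteq Z}\Big(\rho\big(\textstyle\bigcup_{i\in Z'}S_i\big)+|Z\setminus Z'|\Big).$$

**Edmonds' intersection theorem.** Two matroids on $I$ with rank functions $\rho_1,\rho_2$ have a common independent set of size $\min_{Z\subseteq I}\big(\rho_1(Z)+\rho_2(I\setminus Z)\big)$.

## 2. Cofactor rigidity

Let $V$ be a set of $n$ vertices. For $X\subseteq V$, let $K_X$ be the edge set of the complete graph on $X$. Choose points $p_v=(x_v,y_v)\in\mathbb R^2$, $v\in V$, whose coordinates are algebraically independent over $\mathbb Q$. For $e=uv$, let $s_e$ be the slope of the line through $p_u$ and $p_v$. Distinct edges at a common vertex have distinct slopes.

For a positive integer $d$, put
$$W=(\mathbb R^d)^V,\qquad \gamma(s)=(1,s,\dots,s^{d-1})^{\mathsf T},\qquad \Delta=\binom{d+1}2 .$$
Any $d$ vectors $\gamma(s)$ with distinct values of $s$ are linearly independent, by Vandermonde's determinant.

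For an end $v$ of $e$, let $z_{v,e}\in W$ equal $\gamma(s_e)$ in block $v$ and zero elsewhere. Order the ends of each edge $e$ as $(u,v)$, and put
$$r_e=z_{u,e}-z_{v,e}.$$
The *cofactor matroid* $\mathcal C_d$ on $K_V$ is the linear matroid of the vectors $r_e$. It does not depend on the chosen orders. Let $\mathcal C_d^{(2)}$ be the union of two copies of $\mathcal C_d$. Its independent sets are the disjoint unions of two independent sets of $\mathcal C_d$.

### 2.1. Trivial motions

For a real polynomial $F(s,t)$ of total degree at most $d-1$, define $m^F\in W$ by letting $m^F_v$ be the coefficient vector of the polynomial $F(s,y_v-sx_v)$. Let $T$ be the space of all vectors $m^F$.

For $j\ge0$ put $\tau(j)=\sum_{i=0}^{\min(j,d)-1}(d-i)$. Then $\tau(j)=\Delta$ for $j\ge d$, and
$$\tau(j)\ \ge\ \frac{d+1}{2}\min(j,d)\ \ge\ \min(j,\Delta).\tag{1}$$

**Lemma 2.**

(a) For $m\in T$ and $e=uv$, we have $\langle m,z_{u,e}\rangle=\langle m,z_{v,e}\rangle$. Thus $r_e\perp T$.

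(b) The restriction of $T$ to the blocks of $X\subseteq V$ has dimension $\tau(|X|)$. A vector of $T$ that vanishes on $d$ blocks is zero.

*Proof.* We have $\langle m^F,z_{v,e}\rangle=F(s_e,y_v-s_ex_v)$ and $y_u-s_ex_u=y_v-s_ex_v$. This gives (a).

For (b), note that $m^F_v=0$ if and only if $t-y_v+sx_v$ divides $F$. These linear polynomials are pairwise non-proportional. Hence the polynomials $F$ for which $m^F$ vanishes on $X$ form a space of dimension $\binom{d-|X|+1}{2}$ if $|X|<d$, and of dimension $0$ otherwise. The space of all $F$ has dimension $\Delta$, and (b) follows. ∎

It follows that
$$\operatorname{rank}_{\mathcal C_d}(K_X)\le d|X|-\tau(|X|).\tag{2}$$

### 2.2. Extensions

Call a matroid on $K_V$ *$q$-extendable* if the following hold whenever $F$ is independent and $v$ is incident with no edge of $F$.

* **(E0)** Adding at most $q$ edges at $v$ to $F$ gives an independent set.
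* **(E1)** If $uw\in F$, and $N\subseteq V\setminus\{v\}$ has size $q+1$ and contains $u$ and $w$, then $(F\setminus\{uw\})\cup\{vx:x\in N\}$ is independent.

**Lemma 3.** The matroid $\mathcal C_d$ is $d$-extendable, and in it $K_X$ has rank $d|X|-\Delta$ for $|X|\ge d$. The matroid $\mathcal C_d^{(2)}$ is $2d$-extendable, and in it $K_X$ has rank $2(d|X|-\Delta)$ for $|X|\ge4d$.

*Proof.* For $\mathcal C_d$, property (E0) follows by considering block $v$.

For (E1), temporarily move $p_v$ to the midpoint of $p_u$ and $p_w$. All slopes remain defined. We have $s_{vu}=s_{vw}=s_{uw}$, and the $d$ slopes $s_{vx}$ with $x\in N\setminus\{w\}$ are distinct.

Consider a linear dependence on the new edge set. Block $v$ forces the coefficient of $vx$ to vanish for $x\ne u,w$. It also forces the terms of $vu$ and $vw$ to add up to a multiple of $r_{uw}$, and this multiple is zero only if both coefficients are zero. Since $F$ is independent, all coefficients vanish. So some maximal minor is nonzero in this special position. That minor is a rational function of the coordinates over $\mathbb Q$, so it is also nonzero in the original position.

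For $\mathcal C_d^{(2)}$, split $F$ into two $\mathcal C_d$-independent sets. To get (E0), add at most $d$ of the new edges to each. To get (E1), apply (E1) to the set containing $uw$, using $u$, $w$ and $d-1$ further vertices of $N$. Apply (E0) to the other set, using the remaining $d$ vertices.

Adding vertices one at a time by (E0) shows that (2) is an equality. Finally, let $|X|\ge4d$, and take disjoint $d$-sets $A_1,A_2,B_1,B_2\subseteq X$. Form two graphs on $X$:

* The first consists of $K_{A_1\cup A_2}$ and all edges between $B_1$ and $A_1$, between $B_2$ and $A_2$, and between $A_1$ and the vertices outside the four sets.
* The second consists of $K_{B_1\cup B_2}$ and all edges between $A_1$ and $B_2$, between $A_2$ and $B_1$, and between $B_1$ and the vertices outside the four sets.

These graphs are edge-disjoint, and each has $\mathcal C_d$-rank $d|X|-\Delta$ by (E0). ∎

### 2.3. High connectivity gives full rank

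The next proof is a version of the random-ordering argument of [6], which builds on [15].

**Lemma 4.** Let $\rho$ be the rank function of a $q$-extendable matroid on $K_V$. Suppose that there is a constant $c\ge0$ with $\rho(K_X)=q|X|-c$ whenever $|X|\ge2q$. Then every $4q(q+1)$-connected graph $G$ on a set $X\subseteq V$ has rank $q|X|-c$.

*Proof.* Put $\kappa=4q(q+1)$. We use induction on $|X|$. If $|X|=\kappa+1$, then $G$ is complete. Suppose that $|X|>\kappa+1$. We first find a vertex $v$ with
$$\rho(G)\le\rho(G-v)+q.\tag{3}$$

Give the vertices independent uniform labels $\lambda_v\in[0,1]$. Let $h_v$ be the number of neighbours of $v$ with label less than $\min(\lambda_v,1/2)$. For each $v$, choose $\min(q,h_v)$ edges from $v$ to such neighbours. The set $F$ of chosen edges is independent, by (E0) applied in order of increasing label. Moreover,
$$q|X|-|F|=\sum_v(q-h_v)_+ .$$

Put $\varphi_v(t)=\mathbb E\,(q-\operatorname{Bin}(\deg v,t))_+$, a nonincreasing function of $t$. If $t$ is uniform in $[0,1]$, then $\operatorname{Bin}(\deg v,t)$ is uniform on $\{0,\dots,\deg v\}$. Therefore
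$$\mathbb E\,(q-h_v)_+=\int_0^1\varphi_v\big(\min(t,\tfrac12)\big)\,dt\le2\int_0^1\varphi_v(t)\,dt=\frac{q(q+1)}{\deg v+1}<\frac14 .$$

The set $L=\{v:\lambda_v>1/2\}$ has expected size $|X|/2$. So some outcome satisfies $|L|>2(q|X|-|F|)$. Extend $F$ to a basis $B$ of $E(G)$. Since $|B|\le q|X|$, some $v\in L$ is incident with no edge of $B\setminus F$. No other vertex chose an edge to $v$, so $v$ has degree at most $q$ in $B$. This proves (3).

Every pair $uw$ of neighbours of $v$ lies in the closure of $E(G-v)$. Otherwise, add $uw$ to a basis of $E(G-v)$ and apply (E1). This gives an independent subset of $E(G)$ of size $\rho(G-v)+q+1$, contrary to (3).

Let $G'$ be obtained from $G-v$ by making the neighbours of $v$ a clique. Then $\rho(G')=\rho(G-v)$. The graph $G'$ is $\kappa$-connected, because any path through $v$ can be shortcut. By induction, $\rho(G-v)=q(|X|-1)-c$. Now (E0) gives $\rho(G)\ge q|X|-c=\rho(K_X)$. ∎

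From now on, fix $k\ge2$ and put
$$d=4k-4,\qquad K=8d(2d+1)=32(k-1)(8k-7).$$
For an edge $e$ with ordered ends $(u,v)$, put $\sigma(u,e)=1$ and $\sigma(v,e)=-1$.

**Corollary 5.** Let $G=(V,E)$ be $K$-connected.

(a) The set $E$ has rank $2(dn-\Delta)$ in $\mathcal C_d^{(2)}$.

(b) There are real numbers $f_e$, $e\in E$, all nonzero, such that
$$\sum_{e\in E:\,w\in e}\sigma(w,e)\,f_e\,\gamma(s_e)\gamma(s_e)^{\mathsf T}=0\qquad\text{for every }w\in V.\tag{4}$$

*Proof.* Part (a) follows from Lemmas 3 and 4 with $q=2d$.

For (b), use the matroid $\mathcal C_{2d-1}$. For every edge $e$, the graph $G-e$ is $(K-1)$-connected, and $K-1\ge4(2d-1)(2d)$. By Lemmas 3 and 4, the set $E\setminus\{e\}$ spans $\mathcal C_{2d-1}$. Thus each edge has a nonzero coefficient in some linear dependence among the vectors representing $E$ in $\mathcal C_{2d-1}$.

A generic combination $(f_e)$ of these dependences has no zero entry. It satisfies
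$$\sum_{e\ni w}\sigma(w,e)f_es_e^{\,j}=0\qquad(w\in V,\ 0\le j\le2d-2).$$
Every entry of $\gamma(s)\gamma(s)^{\mathsf T}$ is a power $s^j$ in this range, so (4) follows. ∎

## 3. Rigid structures in a digraph

Let $D$ be a $K$-strong digraph on $V$. Fix $R\subseteq V$ with $|R|=\Delta$, which is possible since $n>K>\Delta$. Put $g(v)=d-1$ for $v\in R$ and $g(v)=d$ otherwise. Writing $g(X)=\sum_{v\in X}g(v)$, we have $g(V)=dn-\Delta$.

**Lemma 6.** There are spanning subdigraphs $D^+$ and $D^-$ of $D$ such that:

* neither contains a digon;
* the underlying edge set of each is independent in $\mathcal C_d^{(2)}$;
* every vertex $v$ has out-degree $2g(v)$ in $D^+$ and in-degree $2g(v)$ in $D^-$.

*Proof.* Reversing all arcs exchanges the two tasks, so it suffices to find $D^+$. Let $\rho$ be the rank function of $\mathcal C_d^{(2)}$. For $X\subseteq V$, let $E^+(X)$ be the set of edges underlying arcs of $D$ with tail in $X$.

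We claim that the graph $H=(V,\,E^+(X)\cup K_{V\setminus X})$ is $K$-connected. Let $|S|<K$, so that $D-S$ is strongly connected. If $V\setminus X\subseteq S$, then $H-S$ contains the underlying graph of $D-S$. Otherwise, every vertex of $X\setminus S$ has a directed path in $D-S$ to $V\setminus(X\cup S)$. Up to its first vertex outside $X$, this path lies in $H-S$. Since $V\setminus(X\cup S)$ is a clique of $H$, the graph $H-S$ is connected. This proves the claim.

Put $j=|V\setminus X|$. By (1), we have $\tau(j)\ge|R\setminus X|$. So (2) gives
$$\rho(K_{V\setminus X})\le2(dj-\tau(j))\le2g(V\setminus X).$$
Corollary 5(a), applied to $H$, now yields
$$\rho(E^+(X))\ge2g(V)-2g(V\setminus X)=2g(X).$$

Consider the family containing $2g(v)$ copies of $E^+(\{v\})$ for each $v$. By the last inequality and the Rado–Perfect theorem, it has a system of distinct representatives that is independent in $\mathcal C_d^{(2)}$. Direct each representative of $E^+(\{v\})$ away from $v$. These arcs form $D^+$. ∎

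The digraphs $D^+$ and $D^-$ may use opposite arcs of a digon. The rest of the proof deals with these conflicts.

## 4. A matrix certificate for connectivity

We consider square matrices acting on $W\oplus W$, and write vectors of this space as pairs. Each vertex has $2d$ coordinates, $d$ in each summand. For $X,Y\subseteq V$, let $Q[X,Y]$ be the submatrix of $Q$ with the rows belonging to $X$ and the columns belonging to $Y$.

**Lemma 7.** Let $H$ be a digraph on $V$, where $n\ge2d$. Suppose that a matrix $Q$ has the following properties.

* **(Q1)** $Q(m,0)=0$ and $Q^{\mathsf T}(0,m)=0$ for every $m\in T$.
* **(Q2)** $\operatorname{rank}Q\ge2dn-\Delta$.
* **(Q3)** For distinct $u,v$, the block $Q[u,v]$ has rank at most $2$, and it is zero unless $u\to v$ is an arc of $H$.

Then $H$ is $k$-strong.

*Proof.* Since $\dim T=\Delta$, properties (Q1) and (Q2) give
$$\ker Q=T\oplus0,\qquad\ker Q^{\mathsf T}=0\oplus T.$$

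We have $n\ge2d>k$. Suppose that $H$ is not $k$-strong. Then there is a partition $V=X\cup S\cup Y$ with $X,Y$ nonempty, $|S|\le k-1$, and no arc from $X$ to $Y$. Thus $Q[X,Y]=0$.

One of $X,Y$ has size at most $n/2$. Transposing $Q$, exchanging the two summands and reversing $H$ preserves the hypotheses and exchanges the roles of $X$ and $Y$. So we may assume that $|Y|\le n/2$.

Let $L$ be the space of vectors $\xi$ supported on $Y$ for which $Q\xi$ vanishes on $S$. Then
$$\dim L=2d|Y|-\operatorname{rank}Q[S,Y].$$
Since $|V\setminus Y|\ge d$, Lemma 2(b) shows that no nonzero vector of $\ker Q$ is supported on $Y$. Hence $Q$ is injective on $L$.

For $\xi\in L$, the vector $Q\xi$ is supported on $Y$ and is orthogonal to $0\oplus T$. By Lemma 2(b), the vectors with these two properties form a space of dimension $2d|Y|-\tau(|Y|)$. Comparing dimensions and using (1), we obtain
$$\operatorname{rank}Q[S,Y]\ge\tau(|Y|)\ge\frac{d+1}2\min(|Y|,d).$$

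On the other hand, for each $v\in S$, the matrix $Q[v,Y]$ has $2d$ rows and consists of $|Y|$ blocks of rank at most $2$. Therefore
$$\operatorname{rank}Q[S,Y]\le2|S|\min(|Y|,d).$$
It follows that $4|S|\ge d+1=4k-3$, contrary to $|S|\le k-1$. ∎

## 5. Proof of Theorem 1

We need one consequence of the two matroid theorems.

**Lemma 8.** Let $I$ be a finite set. For each $i\in I$, let $\mathcal B_i$ and $\mathcal A_i$ be finite sets of vectors, and let $\omega_i\in[0,1]$. Suppose that for every $Z\subseteq I$, both $\bigcup_{i\in Z}\mathcal B_i$ and $\bigcup_{i\in Z}\mathcal A_i$ have rank at least $\omega(Z)=\sum_{i\in Z}\omega_i$.

Then there are a set $J\subseteq I$ with $|J|\ge\omega(I)$ and vectors $b_i\in\mathcal B_i$, $a_i\in\mathcal A_i$ for $i\in J$, such that each of the families $(b_i)_{i\in J}$ and $(a_i)_{i\in J}$ is linearly independent.

*Proof.* The Rado–Perfect theorem gives one matroid on $I$ for $(\mathcal B_i)$ and one for $(\mathcal A_i)$. Since $\omega_i\le1$, every $Z$ has rank at least $\omega(Z)$ in both. Edmonds' theorem gives a common independent set of size at least $\omega(I)$. ∎

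Let $D$ be a $K$-strong digraph on $V$. Its underlying simple graph $G=(V,E)$ is $K$-connected. Write $E=E_1\cup E_2$, where $E_1$ corresponds to the single arcs and $E_2$ to the digons. Order the ends of each $e\in E$ as $(u,v)$ so that $u\to v$ is an arc of $D$, and write $e=(u,v)$.

Take $(f_e)$ from Corollary 5(b), and take $R,D^+,D^-$ from Section 3. Choose a real number $s_0$ different from all the slopes. For $w\in R$, let $c_w\in W$ equal $\gamma(s_0)$ in block $w$ and zero elsewhere.

### Step 1. Two independent families

Define an index set $I$ and sets of vectors in $W\oplus W$ by the following table. Each digon has one index, and each single arc has two.

| Index $i$ | $\mathcal B_i$ | $\mathcal A_i$ |
|---|---|---|
| $e$, for $e=(u,v)\in E_2$ | $(z_{u,e},0),\ (z_{v,e},0),\ (0,r_e)$ | $(r_e,0),\ (0,z_{u,e}),\ (0,z_{v,e})$ |
| $e^+$, for $e=(u,v)\in E_1$ | $(z_{u,e},0)$ | $(r_e,0)$ |
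| $e^-$, for $e=(u,v)\in E_1$ | $(0,r_e)$ | $(0,z_{v,e})$ |
| $w$, for $w\in R$ | $(c_w,0)$ | $(0,c_w)$ |

To define the weights, place tokens on the indices. A token on $i$ carries a *left vector* from $\mathcal B_i$ and a *right vector* from $\mathcal A_i$.

* For each arc of $D^+$, with underlying edge $e$ and tail $w$, place a token on $e$ if $e\in E_2$ and on $e^+$ otherwise. Its left vector is $(z_{w,e},0)$ and its right vector is $(r_e,0)$.
* For each arc of $D^-$, with underlying edge $e$ and head $w$, place a token on $e$ if $e\in E_2$ and on $e^-$ otherwise. Its left vector is $(0,r_e)$ and its right vector is $(0,z_{w,e})$.
* For each $w\in R$, place two tokens on $w$, each with left vector $(c_w,0)$ and right vector $(0,c_w)$.

Let $\omega_i$ be half the number of tokens on $i$. Neither $D^+$ nor $D^-$ contains a digon, so $\omega_i\le1$. Each of these digraphs has $2(dn-\Delta)$ arcs, so
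$$\omega(I)=2(dn-\Delta)+\Delta=2dn-\Delta .$$

We claim that the left vectors of the tokens split into two linearly independent families. Each lies in one of the two summands, so we treat the summands separately.

The left vectors in the second summand are the vectors $r_e$ of the edges of $D^-$. They split as required by Lemma 6.

Each left vector in the first summand is supported on a single vertex. At a vertex $w$ there are $2g(w)$ vectors $z_{w,e}$ with distinct slopes, together with two copies of $c_w$ if $w\in R$. Give each family $g(w)$ of the vectors $z_{w,e}$, and one copy of $c_w$ if $w\in R$. Each family then has $d$ vectors with distinct slopes at $w$, and these are independent. This proves the claim.

The right vectors split in the same way, using the independence of $D^+$ and the in-degrees of $D^-$.

For any $Z\subseteq I$, there are $2\omega(Z)$ tokens on $Z$. Their left vectors therefore have rank at least $\omega(Z)$, and so do their right vectors. Lemma 8 gives a set $J\subseteq I$ with
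$$|J|\ge2dn-\Delta\tag{5}$$
and linearly independent families $(b_i)_{i\in J}$ and $(a_i)_{i\in J}$.

We now normalize the vectors of the digons. For each $e\in J\cap E_2$, add $\varepsilon(0,r_e)$ to $b_e$ and add $\varepsilon(r_e,0)$ to $a_e$. For small $\varepsilon>0$, both families remain independent. After multiplying these vectors by nonzero scalars, we have
$$b_e=(\beta_e,r_e),\qquad a_e=(r_e,\alpha_e),\qquad\alpha_e,\beta_e\in\operatorname{span}(z_{u,e},z_{v,e}).\tag{6}$$
For the remaining edges $e\in E_1\cup(E_2\setminus J)$, define $b_e$ and $a_e$ by (6) with $\alpha_e=\beta_e=0$.

By Lemma 2(a), for every $i\in J\cup E$,
$$a_i\perp T\oplus0,\qquad b_i\perp0\oplus T.\tag{7}$$

### Step 2. A family of matrices satisfying (Q1)

For a vector $\xi$ and a vertex $w$, let $\xi^w$ be obtained from $\xi$ by setting to zero all coordinates that do not belong to $w$. Define
$$P=\sum_{e=(u,v)\in E}f_e\,b_e^u\,a_e^{\mathsf T},\qquad C=\sum_{e\in E}\sum_{w\in e}f_e\,(0,z_{w,e})\,(0,\alpha_e^w)^{\mathsf T}.$$
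For $\theta\in\mathbb R^J$, put
$$Q(\theta)=P-C+\sum_{i\in J}\theta_i\,b_ia_i^{\mathsf T}.$$

We show that $Q(\theta)$ satisfies (Q1) for every $\theta$. Let $m\in T$. Clearly $C(m,0)=0$, so (7) gives $Q(\theta)(m,0)=0$.

For the transpose, put $\mu_e=\langle m,z_{w,e}\rangle=\gamma(s_e)^{\mathsf T}m_w$, where $w$ is an end of $e$. By Lemma 2(a), this does not depend on the choice of end. The second component of $b_e^u$ is $z_{u,e}$, so
$$P^{\mathsf T}(0,m)=\sum_{e}f_e\mu_e\,(r_e,\alpha_e),\qquad C^{\mathsf T}(0,m)=\sum_ef_e\mu_e\,(0,\alpha_e).$$
Together with (7), this gives $Q(\theta)^{\mathsf T}(0,m)=\big(\sum_ef_e\mu_er_e,\ 0\big)$. Block $w$ of the first component equals
$$\Big(\sum_{e\ni w}\sigma(w,e)f_e\,\gamma(s_e)\gamma(s_e)^{\mathsf T}\Big)m_w,$$
which is zero by (4). Thus (Q1) holds.

### Step 3. Parameter values that give orientations

Put
$$\Theta_e=\{0,-f_e\}\quad(e\in J\cap E_2),\qquad\Theta_i=\{0,1\}\quad(i\in J\setminus E_2).$$
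Each of these sets has two elements, because $f_e\ne0$.

Let $\theta\in\prod_{i\in J}\Theta_i$, and put $\theta_e=0$ for $e\in E_2\setminus J$. Define an orientation $D_\theta$ of $D$ as follows. For $e=(u,v)\in E_2$, keep $u\to v$ if $\theta_e=0$, and keep $v\to u$ if $\theta_e=-f_e$.

We check that $Q=Q(\theta)$ satisfies (Q3) for $D_\theta$. The matrix $C$ and the terms indexed by $R$ contribute only to diagonal blocks. Every other term is supported on the ends of one edge. Hence $Q[u,v]=0$ for distinct nonadjacent vertices $u,v$.

For an edge $e=(u,v)$, the columns of $Q[u,v]$ and $Q[v,u]$ lie in the span of $(\gamma(s_e),0)$ and $(0,\gamma(s_e))$. Both blocks therefore have rank at most $2$. It remains to check that the block of the missing arc is zero.

* Suppose that $e\in E_1$. The term of $e$ in $P$ and the term indexed by $e^+$, if present, have nonzero rows only at $u$. The term indexed by $e^-$, if present, has nonzero columns only at $v$. So $Q[v,u]=0$.
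* Suppose that $e\in E_2$. The blocks $Q[u,v]$ and $Q[v,u]$ are given by
$$(f_e+\theta_e)\,b_e^u(a_e^v)^{\mathsf T}\qquad\text{and}\qquad\theta_e\,b_e^v(a_e^u)^{\mathsf T},$$
respectively. So the block of the deleted arc is zero.

Thus (Q3) holds.

### Step 4. Rounding

Let $B$ and $A$ be the matrices with columns $(b_i)_{i\in J}$ and $(a_i)_{i\in J}$. Both have full column rank. Choose sets $U,U'$ of $|J|$ coordinates each, such that the row submatrices $B_U$ and $A_{U'}$ are invertible.

The submatrix of $Q(\theta)$ with rows $U$ and columns $U'$ has the form
$$B_U\big(M+\operatorname{diag}(\theta)\big)A_{U'}^{\mathsf T},$$
where $M$ does not depend on $\theta$. Its determinant has degree at most one in each $\theta_i$. It is not the zero polynomial, since the coefficient of $\prod_{i\in J}\theta_i$ is $\det B_U\det A_{U'}\ne0$.

A polynomial of degree at most one in each variable that vanishes on a product of two-element sets is identically zero, by induction on the number of variables. Hence this determinant is nonzero for some $\theta\in\prod_{i\in J}\Theta_i$. For this $\theta$, inequality (5) gives
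$$\operatorname{rank}Q(\theta)\ge|J|\ge2dn-\Delta .$$

So $Q(\theta)$ satisfies (Q1), (Q2) and (Q3) for $D_\theta$. Since $n>K\ge2d$, Lemma 7 shows that $D_\theta$ is a $k$-strong orientation of $D$. This proves Theorem 1. ∎
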